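\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Dt}{\partial_t}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\divv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Energy solutions and strong attractors]{Energy Solutions and Strong Attractors for Cubic Schr\"odinger and Hyperbolic Cahn--Hilliard Equations in 3D Domains}
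\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic Schr\"odinger equation and the Cahn--Hilliard equation with inertial term in a bounded three-dimensional domain, which is Lipschitz for Dirichlet boundary conditions and smooth for Neumann ones. We show that finite energy weak solutions are unique and satisfy the energy equality. In particular, the defocusing cubic Schr\"odinger equation is globally well-posed in the energy space. By the energy method, we then obtain strong uniform attractors for both damped equations, with external forces which need not be translation compact. For the autonomous Cahn--Hilliard equation the attractor is more regular and finite-dimensional, whatever the inertial coefficient.
\end{abstract}

\subjclass[2020]{35B41, 35Q55, 35A02, 35B45}
\keywords{nonlinear Schr\"odinger equation, hyperbolic Cahn--Hilliard equation, uniqueness, energy method, uniform attractors}

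\maketitle
\tableofcontents

\section{Introduction}\label{s1}

Weakly damped dispersive equations do not smooth their solutions in finite time, so energy estimates alone produce attractors only in a {\it weak} topology. A standard way to reach the strong topology is the {\it energy method}, see \cite{Ball,Gh,MRW}. One compares the energy equalities for a weakly convergent sequence of solutions and for its limit, and deduces that the norms converge. Zelik \cite{Z} observed that this still works when the external forces converge only weakly, provided that they can be approximated by functions which are regular either in time or in space.

In this paper we apply that idea to two equations in a bounded domain $\Omega\subset\R^3$ which are not treated in \cite{Z}. The first one is the cubic Schr\"odinger equation
\begin{equation}\label{1.nls}
\Dt\psi+i(-\Delta\psi+|\psi|^2\psi)+\tfrac\gamma2\psi=g(t),
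\end{equation}
and the second one is the hyperbolic Cahn--Hilliard equation
\begin{equation}\label{1.ch}
\Dt^2u+\gamma\Dt u=\Delta\mu,\qquad \mu=-\Delta u+F'(u)-g(t),
\end{equation}
with a quartic potential such as $F(u)=\frac14(u^2-1)^2$. Here the obstacle appears at the very start. As far as we know, neither the uniqueness of finite energy solutions nor the energy equality has been available for these equations in a general bounded domain, even for \eqref{1.nls} with $\gamma=0$ and $g=0$.

Let us recall what is known about \eqref{1.nls}. In plane domains, global strong solutions were constructed by Brezis and Gallouet \cite{BG}. Uniqueness of energy solutions was proved there by Vladimirov \cite{Vl} and Ogawa \cite{Og}, using an argument of Yudovich \cite{Yu}. Burq, G\'erard and Tzvetkov \cite{BGT} obtained the same results on compact 3D manifolds {\it without} boundary by means of Strichartz estimates. For general domains, the known Strichartz estimates \cite{An,BSS} lose too many derivatives for this purpose, although a model convex domain has been handled by Ivanovici \cite{Iv}. The closest result to ours is due to Planchon \cite{Pl}. Using the bilinear virial identities of \cite{PV}, he proved global well-posedness of the conservative Dirichlet problem in smooth bounded 3D domains for data in $H^s$, $1<s\le3$. The energy space corresponds to the missing endpoint $s=1$.

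The picture for \eqref{1.ch} is similar. The 2D theory was developed by Grasselli, Schimperna and Zelik \cite{GSZ2,GSZ}. In bounded 3D domains one has weak and trajectory attractors, which avoid the question of uniqueness \cite{Se,GSZ}. Regular global solutions and smooth attractors are known when the inertial coefficient is small, that is, when $\gamma$ is large \cite{GSSZ,GSZ}. Well-posedness without smallness was obtained by Savostianov and Zelik \cite{SZ} for the Cahn--Hilliard--Oono variant in the whole space, where lossless Strichartz estimates hold.

Our goal is to settle these questions for an arbitrary bounded {\it Lipschitz} domain with Dirichlet conditions and an arbitrary smooth bounded domain with {\it Neumann} conditions. We prove the following.

1) Finite energy weak solutions of \eqref{1.nls} and \eqref{1.ch} are unique, with no auxiliary space-time condition. They are global, satisfy the energy equality and depend continuously on the data in the energy norm (Theorems \ref{Th.uniq} and \ref{Th.wp}, Corollary \ref{Cor.dis}). Locally in time, the same holds for focusing nonlinearities.

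2) For every $\gamma>0$ both equations have a strong uniform attractor if the force is a sum of a time regular and a space regular function (Theorem \ref{Th.attr}).

3) For every $\gamma>0$ the attractor of the autonomous equation \eqref{1.ch} is more regular and has finite fractal dimension (Theorem \ref{Th.dim}).

The new tool is the bilinear estimate of Proposition \ref{Prop.bil}. For free waves in smooth Dirichlet domains it is essentially Planchon's estimate, and we follow him in combining a two-particle virial identity with local elliptic bounds. The difference is that our version admits source terms one derivative rougher than the solutions and is square summable in both frequencies. A cubic nonlinearity produces exactly such sources. Only one logarithm is then lost, which is what Yudovich's argument can afford. For Neumann conditions we also need a new multiplier. No Strichartz estimates are used. We do not treat super-cubic growth, nor the regularity of the attractor of \eqref{1.nls}.

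The text is arranged in the following way. Section \ref{s2} writes both equations in a common form and recalls the classes of external forces. The bilinear estimate is proved in Section \ref{s3}, and well-posedness in Section \ref{s4}. Section \ref{s5} deals with uniform attractors and Section \ref{s6} with the autonomous Cahn--Hilliard equation.

\section{Equations, external forces and attractors: preliminaries}\label{s2}

This section fixes the setting and collects the known facts which we use.

\subsection{Spaces} Let $\Omega\subset\R^3$ be a bounded domain and $A=-\Delta$. We always assume one of the following:

(Dir) $\partial\Omega$ is Lipschitz and the boundary conditions are Dirichlet;

(Neu) $\partial\Omega$ is $C^\infty$ and the boundary conditions are Neumann.

Functions are complex valued, $(a,b):=\Re\int_\Omega a\bar b\,dx$, and $\|\cdot\|$ is the $L^2$-norm. We set $B:=1+A$, $H^s:=D(B^{s/2})$ and $\|a\|_s:=\|B^{s/2}a\|$. Thus $H^1$ is $H^1_0(\Omega)$ or $H^1(\Omega)$, and $H^1\subset L^6$, $L^{6/5}\subset H^{-1}$. The letters $M,N$ denote dyadic numbers $1,2,4,\dots$. The spectral projectors of $B^{1/2}$ onto $[M,2M)$, $[1,M)$ and $[M,\infty)$ are $P_M$, $P_{<M}$ and $P_{\ge M}$. Finally,
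\[
K_M(z):=M^3(1+M^2|z|^2)^{-7/2},\qquad K_M*\varphi(x):=\int_\Omega K_M(x-y)\varphi(y)\,dy .
\]
Note that $|\nabla K_M|\le CMK_M$.

\begin{lemma}\label{Lem.ell} Let $b\in H^2$ and $\beta:=(1+M^{-2}A)b$. Then, uniformly in $M$,
\begin{equation}\label{2.ell}
|b|^2\le CK_M*|\beta|^2,\qquad M^{-2}K_M*|\nabla b|^2\le CK_M*(|b|^2+|\beta|^2).
\end{equation}
In particular,
\begin{equation}\label{2.bern}
\|P_Mb\|_{L^\infty}\le CM^{3/2}\|P_Mb\|,\qquad \|P_{\ge N}b\|_{L^\infty}\le CN^{-1/2}\|b\|_2 .
\end{equation}
\end{lemma}
\begin{proof} In both cases the heat kernel of $A$ lies between $0$ and $C(1+t^{-3/2})e^{-c|x-y|^2/t}$, see \cite[Section 3.2]{Da}. Integrating against $M^2e^{-M^2t}dt$, we get
\[
|b(x)|\le CM^2\int_\Omega|x-y|^{-1}e^{-cM|x-y|}|\beta(y)|\,dy .
\]
By the Cauchy--Schwarz inequality, $|b(x)|^2\le CM^3\int_\Omega e^{-cM|x-y|}|\beta|^2dy$, which gives the first estimate. For the second one, we test $Ab=M^2(\beta-b)$ with $K_M(x-\cdot)b$ and use $|\nabla K_M|\le CMK_M$. Estimates \eqref{2.bern} follow since $K_M\le M^3$.
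\end{proof}

\subsection{A common form of the equations} For $\psi=u+iv$ we consider
\begin{equation}\label{2.eq}
\Dt\psi+i(A\psi+f(\psi))+\gamma_1u+i\gamma_2v=g(t),\qquad f(\psi):=\nabla F(\psi)+f_0 .
\end{equation}
Here $\mathbb C$ is identified with $\R^2$, $\gamma_1,\gamma_2\in\R$, $\gamma:=\gamma_1+\gamma_2$, and
\begin{equation}\label{2.F}
F\in C^2(\R^2,\R),\quad |D^2F(z)|\le C(1+|z|^2),\quad f_0\in L^2(\Omega),\quad g\in L^2_{loc}(\R,H^1).
\end{equation}
The term $f_0$ allows for a less regular stationary force.

\begin{definition} An {\it energy solution} on a compact interval $I$ is a function $\psi\in L^\infty(I,H^1)$ which satisfies \eqref{2.eq} as an $H^{-1}$-valued distribution.
\end{definition}

For such a solution $\Dt\psi\in L^2(I,H^{-1})$, so $\psi$ is continuous in $L^2$ and weakly continuous in $H^1$. We are mainly interested in two cases:

(S) $F(z)=\frac14|z|^4$ and $\gamma_1=\gamma_2\ge0$;

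(CH) $\gamma_1=0$, $\gamma_2\ge0$, $f_0$ is real, $g$ is purely imaginary, and $F=F(u)$ satisfies $uF'(u)\ge2F(u)-C$ and $F(u)/u^2\to\infty$ as $|u|\to\infty$.

Case (S) is equation \eqref{1.nls}. Case (CH) includes all quartic polynomials $F$ with positive leading coefficient, and \eqref{2.eq} then reads
\begin{equation}\label{2.ch}
\Dt u=Av,\qquad \Dt v+\gamma v+Au+F'(u)+f_0=\Im g .
\end{equation}
Eliminating $v$, we obtain \eqref{1.ch} with the force $\Im g-f_0$, the boundary condition being imposed on $u$ and $\mu$. Conversely, a solution of \eqref{1.ch} with $(u,\Dt u)\in L^\infty(I,H^1\times H^{-1})$ gives an energy solution of \eqref{2.ch} through $v=A^{-1}\Dt u$.

Under (Neu), as usual, we take $\Dt u$ with zero mean, and the mean of $v$ is found from
\begin{equation}\label{2.mean}
\tfrac d{dt}\langle v\rangle+\gamma\langle v\rangle=\langle\Im g-F'(u)-f_0\rangle .
\end{equation}
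The mean $\langle u\rangle$ is then conserved, and we assume that the origin of $u$ is chosen so that it vanishes. Accordingly, the phase space is $W:=\{\psi\in H^1:\langle u\rangle=0\}$ for (CH) with (Neu), and $W:=H^1$ otherwise.

\subsection{External forces and uniform attractors} The space $L^2_b(\R,H^1)$ has the norm $\sup_t\|g\|_{L^2((t,t+1),H^1)}$. The {\it hull} $\cH(g)$ of $g\in L^2_b(\R,H^1)$ is the closure of the set of time shifts of $g$ in the weak topology of $L^2_{loc}(\R,H^1)$. It is weakly compact and bounded in $L^2_b(\R,H^1)$.

\begin{definition}[\cite{Z}] A function $g\in L^2_b(\R,H^1)$ is {\it time regular} if it is a limit in this space of functions all of whose time derivatives belong to $C_b(\R,H^1)$. It is {\it space regular} if it is a limit of functions with finite-dimensional range.
\end{definition}

Neither property implies translation compactness. Suppose that the solution operators $U_h(t,\tau):W\to W$ of \eqref{2.eq} with the forces $h\in\cH(g)$ are well defined, and let $\mathcal K_h$ be the set of solutions which are defined and bounded in $W$ for all $t\in\R$. We use the following criterion, see \cite{CV,LWZ} and \cite[Section 4]{Z}.

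\begin{theorem}\label{Th.abs} Assume that:

1) $\|U_h(t,\tau)\xi\|_1\le Q(\|\xi\|_1)e^{-\alpha(t-\tau)}+C_*$ for $t\ge\tau$, where $\alpha>0$, $C_*$ and the monotone function $Q$ do not depend on $h\in\cH(g)$;

2) if $\xi_n\to\xi$ and $h_n\to h$ weakly, then $U_{h_n}(t,\tau)\xi_n\to U_h(t,\tau)\xi$ weakly;

3) the sequence $U_{h_n}(0,\tau_n)\xi_n$ is precompact in $W$ whenever $\xi_n$ is bounded, $h_n\in\cH(g)$ and $\tau_n\to-\infty$.

Then the set
\begin{equation}\label{2.attr}
\cA=\bigcup_{h\in\cH(g)}\mathcal K_h\big|_{t=0}
\end{equation}
is a strong uniform attractor. That is, it is compact in $W$ and attracts bounded sets in the norm of $W$ as $t-\tau\to\infty$, uniformly in $\tau$ and $h\in\cH(g)$.
\end{theorem}

\section{A bilinear estimate for the linear equation}\label{s3}

In this section we estimate products of solutions of the inhomogeneous linear Schr\"odinger equation. We write
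\[
\cL a:=\Dt a+iAa,\qquad [a]_s^2:=\|a\|_s^2+\|\cL a\|_{s-1}^2 ,
\]
so $[a]_s$ is a function of time and $\sum_M[P_Ma]_s^2=[a]_s^2$. For $I=[t_0,t_1]$, let $\mathcal X^s$ consist of all $a\in L^\infty(I,H^s)$ with $\cL a\in L^2(I,H^{s-1})$. We call $a$ {\it finite-mode} if $a\in\mathcal X^0$ and $a=P_{<N}a$ for some $N$. The constants below are independent of $I$, $M$ and $N$.

\subsection{The multiplier} Let $\cO:=\Omega\times\Omega\subset\R^6$, with outer normal $n$. Differential operators applied to functions on $\cO$ act in all six variables. Put
\[
\rho(x,y):=(M^{-2}+|x-y|^2)^{1/2}.
\]
A direct computation gives $|D^k\rho|\le C_k\rho^{1-k}$ and, for $\zeta=(\zeta_x,\zeta_y)\in\mathbb C^6$,
\begin{equation}\label{3.rho}
D^2\rho(\zeta,\bar\zeta)\ge M^{-2}\rho^{-3}|\zeta_x-\zeta_y|^2\ge M^{-2}K_M|\zeta_x-\zeta_y|^2,\qquad -\Delta^2\rho=60K_M,
\end{equation}
where $K_M=K_M(x-y)$.

\begin{lemma}\label{Lem.mult} Let $\partial\Omega$ be smooth. There is a smooth real vector field $X=\nabla\Phi+Y$ on $\overline\cO$ such that
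\begin{gather}
|X|+|DY|\le C,\qquad |\Delta\Phi|+|D^2Y|\le C\rho^{-1},\label{3.X1}\\
D^2\Phi\ge D^2\rho-C,\qquad -\Delta^2\Phi\ge60K_M-C\rho^{-2},\label{3.X2}
\end{gather}
and, on $\partial\cO$,
\begin{equation}\label{3.X3}
X\cdot n\le0\ \text{ for {\rm(Dir)}};\qquad X\cdot n=0,\ \ |\partial_n\Delta\Phi|\le C\rho^{-1}\ \text{ for {\rm(Neu)}}.
\end{equation}
For {\rm(Dir)}, the constant depends only on the diameter of $\Omega$ and on the $C^2$-norm of a smooth field $Z$ whose outer normal component on $\partial\Omega$ is at least $1$.
\end{lemma}
\begin{proof} For (Dir) we take $\Phi=\rho$ and $Y=-(Z(x),Z(y))$.

For (Neu) we add a reflected weight. Let $d\in C_0^\infty(\R^3)$ be positive in $\Omega$ and equal to the signed distance to $\partial\Omega$ near the boundary. Set
\begin{gather*}
\sigma:=(\rho^2+4d(x)d(y))^{1/2},\qquad r(x,y):=d(y)-d(x)-\nabla d(x)\cdot(y-x),\\
\Phi:=\rho+\sigma,\qquad Y:=-2\rho^{-1}\big(r(x,y)\nabla d(x),\ r(y,x)\nabla d(y)\big).
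\end{gather*}
Since $|D^kr|\le C|x-y|^{2-k}$ for $k\le2$, we have $|D^kY|\le C\rho^{1-k}$ for $k\le2$. If $x\in\partial\Omega$, then $\sigma=\rho$ and $\nabla d(x)\cdot\nabla_x\Phi=2r(x,y)/\rho$. Hence $X\cdot n=0$ there, and by symmetry on all of $\partial\cO$.

Note that $\rho\le\sigma$ and $d(x)+d(y)\le C\sigma$. Fix a small $\sigma_0>0$. Where $\sigma\ge\sigma_0$, the derivatives of $\sigma$ are bounded and the remaining claims follow from \eqref{3.rho}; for \eqref{3.X3}, recall that $\rho=\sigma$ on $\partial\cO$.

Now let $\sigma<\sigma_0$ at a point $(x_0,y_0)$, so that $|\nabla d(x_0)|=1$. Let $\ell$ be the first order Taylor polynomial of $d$ at $x_0$, and let $x^*$ be the mirror image of $x$ in the plane $\ell=0$. Then
\[
\tilde\sigma(x,y):=(\rho^2+4\ell(x)\ell(y))^{1/2}=\rho(x^*,y),
\]
so $\tilde\sigma$ is convex and $\Delta^2\tilde\sigma\le0$. At $x_0$ and $y_0$ we have $|D^k(d-\ell)|\le C\sigma^{2-k}$ and $|D^kd|+|D^k\ell|\le C\sigma^{1-k}$ for $k\le4$. Therefore $|D^k(\sigma^2-\tilde\sigma^2)|\le C\sigma^{3-k}$ at $(x_0,y_0)$. If $\sigma_0$ is small, $\sigma$ and $\tilde\sigma$ are comparable at this point and their derivatives of order $k$ are $O(\sigma^{1-k})$. Dividing by $\sigma+\tilde\sigma$, we find
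\[
|D^k(\sigma-\tilde\sigma)|\le C\sigma^{2-k}\quad\text{at }(x_0,y_0),\quad k\le4 .
\]
This gives \eqref{3.X1} and \eqref{3.X2}. Finally, let $x_0\in\partial\Omega$. The function $\rho+\tilde\sigma$ is even under $x\mapsto x^*$, so $\partial_n\Delta(\rho+\tilde\sigma)=0$ at $(x_0,y_0)$, and the case $k=3$ gives \eqref{3.X3}. The face $y\in\partial\Omega$ is symmetric.
\end{proof}

\subsection{The interaction estimate} The next inequality is of interaction Morawetz type, compare \cite{CKSTT,PV,Pl}.

\begin{proposition}\label{Prop.mor} For finite-mode functions $a$ and $b$,
\begin{multline}\label{3.mor}
\int_I\!\int_\cO K_M(x-y)\Big(|a(x)b(y)|^2+M^{-2}|b(y)\nabla a(x)-a(x)\nabla b(y)|^2\Big)dx\,dy\,dt\\
\le C\int_I\big([a]_1^2\|b\|^2+\|a\|^2[b]_1^2\big)dt+C\sum_{t=t_0,t_1}\|a\|\|b\|\big(\|a\|_1\|b\|+\|a\|\|b\|_1\big).
\end{multline}
\end{proposition}
\begin{proof} Suppose first that $\partial\Omega$ is smooth. We only use that $a$ and $b$ are finite combinations, with coefficients in $W^{1,2}(I)$, of functions from $C^\infty(\overline\Omega)$ satisfying the boundary condition. The product $\Psi:=a(x)b(y)$ solves
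\[
\Dt\Psi-i\Delta\Psi=\Theta:=(\cL a)(x)\,b(y)+a(x)(\cL b)(y)
\]
with the same type of boundary condition on $\partial\cO$. Let $\mathcal M:=\Im\int_\cO\bar\Psi\,X\cdot\nabla\Psi$. Since $(X\cdot n)\Psi=0$ on $\partial\cO$,
\[
\mathcal M'=\Im\int_\cO\Dt\bar\Psi\,(2X\cdot\nabla\Psi+\Psi\divv X).
\]
Inserting the equation and integrating by parts, we obtain
\begin{multline*}
\mathcal M'=2\Re\int_\cO DX(\nabla\Psi,\nabla\bar\Psi)-\frac12\int_\cO\Delta^2\Phi\,|\Psi|^2+\frac12\int_\cO\nabla\divv Y\cdot\nabla|\Psi|^2\\
+\int_{\partial\cO}\Big(\tfrac12\partial_n\Delta\Phi\,|\Psi|^2-X\cdot n\,|\partial_n\Psi|^2\Big)+\Im\int_\cO\bar\Theta\,(2X\cdot\nabla\Psi+\Psi\divv X).
\end{multline*}
The Hardy inequality in $x$ gives $\|\Psi/\rho\|_{L^2(\cO)}\le C\|\Psi\|_{H^1(\cO)}$. For (Dir) the boundary integral is non-negative. For (Neu) its modulus is at most $C\int_{\partial\cO}|\Psi|^2/\rho$. This is bounded by $C\|\Psi\|^2_{H^1(\cO)}$, as one sees by applying the divergence theorem to $(\nabla d(x),\nabla d(y))|\Psi|^2/\rho$. Thus, by \eqref{3.rho}--\eqref{3.X2},
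\[
\mathcal M'\ge\int_\cO K_M\big(30|\Psi|^2+2M^{-2}|(\nabla_x-\nabla_y)\Psi|^2\big)-C\|\Psi\|_{H^1(\cO)}^2-C\|\Theta\|^2_{L^2(\cO)} .
\]
As $|\mathcal M|\le C\|\Psi\|_{L^2(\cO)}\|\nabla\Psi\|_{L^2(\cO)}$, integration over $I$ gives \eqref{3.mor}.

Now let $\Omega$ be Lipschitz, with (Dir). By \cite[Theorem 1.12]{Ve}, there are smooth domains $\Omega_j\Subset\Omega$ exhausting $\Omega$ and a single smooth field $Z$ whose normal component is at least $1$ on every $\partial\Omega_j$. Define $a_j(t)\in H^1_0(\Omega_j)$ by $\Delta a_j=\Delta a$ in $\Omega_j$, and $b_j$ in the same way. Eigenfunctions are smooth inside $\Omega$, so \eqref{3.mor} holds for $a_j,b_j$ in $\Omega_j$, with $C$ independent of $j$. The map $a\mapsto a_j$ is the orthoprojector onto $H^1_0(\Omega_j)$ for the Dirichlet inner product, and it converges strongly to the identity. Hence, after extension by zero, $a_j\to a$ in $W^{1,2}(I,H^1)$ and $1_{\Omega_j}(\Dt a_j-i\Delta a_j)\to\cL a$ in $L^2(I\times\Omega)$. The same is true for $b_j$, and we pass to the limit.
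\end{proof}

\subsection{Summation over frequencies} We come to the key estimate of the paper.

\begin{proposition}\label{Prop.bil} Let $a\in\mathcal X^0$ and $b=P_Mb\in\mathcal X^1$. Then
\begin{equation}\label{3.bil}
\int_I\|ab\|^2dt\le Cq(a),\qquad q(a):=\int_I[a]_0^2[b]_1^2\,dt+M^{-1}\sum_{t=t_0,t_1}\|a\|^2\|b\|_1^2 .
\end{equation}
\end{proposition}
\begin{proof} Since $q(a)=\sum_Nq(P_Na)$ and $b$ is bounded, we may assume that $a$ is finite-mode. Put
\[
\beta:=(1+M^{-2}A)b,\quad \beta':=(1+M^{-2}A)\beta,\quad \omega:=K_M*|\beta|^2,\quad \|e\|_\omega^2:=\int_\Omega\omega|e|^2dx .
\]
The norms of $\beta$ and $\beta'$ which occur in \eqref{3.mor} are comparable with those of $b$. By \eqref{2.ell}, it is enough to estimate $\int_I\|a\|_\omega^2dt$.

Let $N\ge M$ and let $e=P_{<2N}e$ be finite-mode. Then $[e]_1\le2N[e]_0$ and $\|b\|\le M^{-1}\|b\|_1$. So for the pairs $(e,\beta)$ and $(e,\beta')$ the right-hand side of \eqref{3.mor} is at most $CN^2M^{-2}q(e)$. By the second inequality of \eqref{2.ell},
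\begin{multline*}
M^{-2}\|\nabla e\|_\omega^2\le2M^{-2}\int_\cO K_M|\beta(y)\nabla e(x)-e(x)\nabla\beta(y)|^2\\
+C\int_\cO K_M|e(x)|^2\big(|\beta(y)|^2+|\beta'(y)|^2\big).
\end{multline*}
Consequently,
\begin{equation}\label{3.block}
\int_I\big(M^2\|e\|_\omega^2+\|\nabla e\|_\omega^2\big)dt\le CN^2q(e).
\end{equation}
With $N=M$ this gives $\int_I\|P_{<M}a\|_\omega^2dt\le Cq(a)$.

For $M\le N\le N'$ set $e:=P_Na$ and $e':=(N')^2B^{-1}P_{N'}a$, so that $q(e')\le q(P_{N'}a)$. Since $\omega e\in H^1$ and $|\nabla\omega|\le CM\omega$,
\begin{multline*}
(N')^2|(\omega P_Na,P_{N'}a)|=|(\nabla(\omega e),\nabla e')+(\omega e,e')|\\
\le C\big(M\|e\|_\omega+\|\nabla e\|_\omega\big)\big(M\|e'\|_\omega+\|\nabla e'\|_\omega\big).
\end{multline*}
We integrate in time, apply \eqref{3.block} to both factors and sum:
\[
\int_I\|P_{\ge M}a\|_\omega^2dt\le C\sum_{M\le N\le N'}\frac N{N'}\,q(P_Na)^{1/2}q(P_{N'}a)^{1/2}\le Cq(a).
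\]
This completes the proof.
\end{proof}

\begin{corollary}\label{Cor.log} Let $a\in\mathcal X^0$, $b\in\mathcal X^1$, $N\ge2$ and $\varepsilon>0$. Then
\begin{equation}\label{3.log}
\int_I\|aP_{<N}b\|^2dt\le C_\varepsilon\log N\int_I[a]_0^2[b]_1^2\,dt+\varepsilon\sup_I\|a\|^2\|b\|_1^2 .
\end{equation}
\end{corollary}
\begin{proof} Fix a large $M_0$. By \eqref{2.bern}, $\sum_{M<M_0}\|P_Mb\|_{L^\infty}\le CM_0^{1/2}\|b\|_1$, so these frequencies contribute to the first term. For the others, \eqref{3.bil} gives
\begin{multline*}
\sum_{M_0\le M<N}\|aP_Mb\|_{L^2(I\times\Omega)}\\
\le C\sum_{M<N}\Big(\int_I[a]_0^2[P_Mb]_1^2dt\Big)^{1/2}+CM_0^{-1/2}\sup_I\|a\|\|b\|_1 .
\end{multline*}
The last sum has $\log_2N$ terms. We apply the Cauchy--Schwarz inequality to it and choose $M_0=M_0(\varepsilon)$.
\end{proof}

\section{Energy solutions: uniqueness and the energy equality}\label{s4}

We now return to \eqref{2.eq}, at first under the sole assumption \eqref{2.F}. Let $k(t):=1+\|g(t)\|_1^2$. Given $R>0$, we call an interval $J$ {\it short} if $\int_Jk\,dt\le\delta$, where $\delta=\delta(R)\le1$ is small enough. The constants in this section may depend on $R$.

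\begin{theorem}\label{Th.uniq} Let $\psi_1,\psi_2$ be energy solutions of \eqref{2.eq} on a short interval $J$, with $\|\psi_j\|_1\le R$. Then
\begin{equation}\label{4.hold}
\|\psi_1(t)-\psi_2(t)\|\le C\|\psi_1(\tau)-\psi_2(\tau)\|^{1/2},\qquad t,\tau\in J.
\end{equation}
In particular, energy solutions are unique both forward and backward in time.
\end{theorem}
\begin{proof} The function $\bar\psi(-t)$ solves an equation of the same form, so we may take $t\ge\tau$. Since $H^1\subset L^6$, we have $[\psi_j]_1^2\le Ck$. The difference $w:=\psi_1-\psi_2$ satisfies $|\cL w|\le C(1+|\psi_1|^2+|\psi_2|^2)|w|$. Hence $\|\cL w\|_{L^{6/5}}\le C\|w\|$ and
\begin{equation}\label{4.w}
[w]_0\le C\|w\|,\qquad \tfrac d{dt}\|w\|^2=2(\cL w,w)\le C\big(\|w\|^2+\|w\psi_1\|^2+\|w\psi_2\|^2\big).
\end{equation}
For the high frequencies of $\psi_j$, interpolation between $L^2$ and $L^6$ gives
\begin{equation}\label{4.tail}
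\|wP_{\ge N}\psi_j\|^2\le\|w\|_{L^6}^2\|P_{\ge N}\psi_j\|_{L^3}^2\le CN^{-1}.
\end{equation}
For the low frequencies we use \eqref{3.log} with a small $\varepsilon=\varepsilon(R)$. Then $y(t):=\sup_{[\tau,t]}\|w\|^2$ satisfies
\[
y(t)\le y(\tau)+\tfrac12y(t)+CN^{-1}+C\log N\int_\tau^tk\,y\,ds .
\]
By the Gronwall inequality,
\[
y(t)\le C(y(\tau)+N^{-1})N^{C\delta}\le C(y(\tau)+N^{-1})N^{1/2}.
\]
If $y(\tau)=0$, we let $N\to\infty$. Otherwise we take $N$ comparable with $2+1/y(\tau)$ and obtain \eqref{4.hold}.
\end{proof}

\begin{remark}\label{Rem.comp} By the Aubin--Lions lemma, a sequence bounded in $L^\infty(I,H^1)\cap W^{1,2}(I,H^{-1})$ has a subsequence which converges in $C(I,L^4)$ and weakly in $H^1$ for every $t$. Along it, $f(\psi_n)$ converges in $C(I,L^{4/3})\subset C(I,H^{-1})$. This allows us to pass to the limit in \eqref{2.eq}, even if the forces converge only weakly.
\end{remark}

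Let $V(\psi):=\int_\Omega F(\psi)\,dx+(f_0,\psi)$ and $E(\psi):=\frac12\|\nabla\psi\|^2+V(\psi)$. The equation formally gives
\begin{gather}
\tfrac d{dt}E(\psi)=(A\psi+f(\psi),\,g-\gamma_1u-i\gamma_2v),\label{4.E}\\
\tfrac d{dt}(u,v)+\gamma(u,v)=\|\n\nabla v\|^2-\|\nabla u\|^2-(f(\psi),\bar\psi)+(i\bar\psi,g).\label{4.uv}
\end{gather}
The second identity is legitimate for every energy solution, but the first one has to be proved. Put $\kappa:=\frac12(\gamma_2-\gamma_1)$ and
\[
\cE(\psi):=E(\psi)+\kappa(u,v),\qquad G(\psi,g):=\gamma V(\psi)-\tfrac\gamma2(f(\psi),\psi)+(f(\psi)+i\kappa\bar\psi,g).
\]
In view of \eqref{4.uv}, identity \eqref{4.E} is equivalent to
\begin{equation}\label{4.en}
e^{\gamma t}\cE(\psi(t))-e^{\gamma\tau}\cE(\psi(\tau))=\int_\tau^te^{\gamma s}\big(G(\psi,g)+(\nabla\psi,\nabla g)\big)ds .
\end{equation}
Note that $\cE(\psi)-\frac12\|\psi\|_1^2$ is weakly continuous on bounded sets of $H^1$. We deduce \eqref{4.en} from uniqueness by the classical time reversal argument, see \cite[Section 3.3]{Ca} and \cite{Gh}.

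\begin{theorem}\label{Th.wp} 1) Let $\|\xi\|_1\le R$, let $J$ be short and $\tau\in J$. Then there is a unique energy solution on $J$ with $\psi(\tau)=\xi$, and it satisfies $\|\psi\|_1\le R+1$.

2) Every energy solution satisfies \eqref{4.en} and is continuous in $H^1$.

3) The map $\xi\mapsto\psi$ of part 1) is continuous from $H^1$ to $C(J,H^1)$.
\end{theorem}
\begin{proof} Let $\psi_N$ be the Galerkin approximations, obtained by replacing $f$, $g$ and $\xi$ by $P_{<N}f$, $P_{<N}g$ and $P_{<N}\xi$. They satisfy \eqref{4.en} with $P_{<N}g$ in place of $g$. As long as $\|\psi_N\|_1\le R+1$, we have
\[
\|\Dt\psi_N\|_{-1}+|\tfrac d{dt}\cE(\psi_N)|\le Ck .
\]
The functional $\cE-\frac12\|\cdot\|_1^2$ is uniformly continuous for the $H^{-1}$-metric on balls of $H^1$. So $\|\psi_N\|_1^2$ changes by an amount which tends to zero with $\delta$, uniformly in $N$. By continuity, $\|\psi_N\|_1\le R+1$ on all of $J$ if $\delta$ is small. Remark \ref{Rem.comp} and Theorem \ref{Th.uniq} now give part 1).

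In the limit $N\to\infty$, the right-hand side of \eqref{4.en} and the term at time $\tau$ converge, while the term at time $t$ is lower semicontinuous. Hence \eqref{4.en} holds with ``$\le$'' for all $t\in J$, on both sides of $\tau$. By uniqueness, any energy solution coincides on a short interval with the Galerkin limit started from any of its own values. We may therefore exchange $t$ and $\tau$, which gives the opposite inequality. Thus \eqref{4.en} holds on short intervals and, by addition, on all intervals. It follows that $\|\psi(t)\|_1$ is continuous. Together with weak continuity, this proves part 2).

Let $\xi_n\to\xi$ in $H^1$. By \eqref{4.hold}, the corresponding solutions converge to $\psi$ in the sense of Remark \ref{Rem.comp}. By dominated convergence in \eqref{4.en}, $\|\psi_n(t)\|_1\to\|\psi(t)\|_1$ uniformly on $J$. So, if $t_n\to t$, then $\psi_n(t_n)\to\psi(t)$ weakly with convergence of norms, hence strongly. This is part 3).
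\end{proof}

\begin{corollary}\label{Cor.dis} In cases {\rm(S)} and {\rm(CH)}, equation \eqref{2.eq} is globally well-posed in $W$. If, moreover, $\gamma>0$ and $g\in L^2_b(\R,H^1)$, then assumptions 1) and 2) of Theorem \ref{Th.abs} hold.
\end{corollary}
\begin{proof} Let $y:=\cE(\psi)+C_0$ with $C_0$ large. In case (S), $y\ge1+c(\|\psi\|_1^2+\|\psi\|_{L^4}^4)$. In case (CH), the Poincar\'e inequality gives $|(u,v)|\le C\|u\|\|\nabla v\|$, so $y\ge1+c(\|\nabla\psi\|^2+\|u\|^2)$.

In both cases $V(\psi)-\frac12(f(\psi),\psi)\le C+\frac12(f_0,\psi)\le Cy^{1/2}$. The last term of $G$ is at most $Cy^{3/4}\|g\|_1$ for (S) and equals $\kappa(u,\Im g)$ for (CH). Therefore \eqref{4.en} yields $y'+\gamma y\le C(1+\|g\|_1)y^{3/4}$, that is,
\[
(y^{1/4})'+\tfrac\gamma4y^{1/4}\le C(1+\|g\|_1).
\]
This controls $\|\psi\|_1$, except for the mean of $v$ in case (CH) with (Neu), which is then controlled by \eqref{2.mean}. Global existence for $t\ge\tau$ and the dissipative estimate follow. Weak continuity follows from Remark \ref{Rem.comp} and uniqueness.
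\end{proof}

The same logarithmic estimate propagates regularity, in the manner of \cite{BG}.

\begin{proposition}\label{Prop.reg} Let $g=0$ and $\xi\in H^2$ in part 1) of Theorem \ref{Th.wp}. Then
\[
\|\psi(t)\|_2\le C(1+\|\xi\|_2)^2,\qquad t\in J.
\]
\end{proposition}
\begin{proof} We argue for $t\ge\tau$, with a Galerkin approximation which we again denote by $\psi$. Its derivative $w:=\Dt\psi$ satisfies \eqref{4.w} with $\psi_1=\psi_2=\psi$. Moreover, $[\psi]_1\le C$ and $\|w+iA\psi\|\le C$.

Let $S:=2+\sup_{t\in J,\,t\ge\tau}\|w\|^2$ and take $N\in[S,2S)$. By \eqref{2.bern}, $\|P_{\ge N}\psi\|_{L^\infty}\le C$, and we use this instead of \eqref{4.tail}. The proof of Theorem \ref{Th.uniq} then gives $S\le C(1+\|w(\tau)\|^2)S^{1/2}$. This bounds $S$ uniformly with respect to the approximation.
\end{proof}

\section{Strong uniform attractors via the energy method}\label{s5}

With the energy equality at hand, we can verify asymptotic compactness along the lines of \cite{Z}. The only term in the integral \eqref{4.en} which does not respect weak convergence is $(\nabla\psi,\nabla g)$. It is handled by approximating the force.

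\begin{lemma}\label{Lem.force} Let $g$ be a sum of a time regular and a space regular function. Let $I$ be a compact interval and $\mathcal B$ a set of functions $\phi$ with $\sup_I\|\phi\|_1+\|\cL\phi\|_{L^2(I\times\Omega)}\le R$. Then
\[
\Lambda_N(\phi,h):=\int_Ie^{\gamma s}(\nabla P_{\ge N}\phi,\nabla h)\,ds\to0\quad\text{as }N\to\infty,
\]
uniformly in $\phi\in\mathcal B$ and $h\in\cH(g)$.
\end{lemma}
\begin{proof} We have two bounds:
\begin{equation}\label{5.two}
|\Lambda_N(\phi,h)|\le C\|P_{\ge N}h\|_{L^2_b(\R,H^1)},\qquad |\Lambda_N(\phi,h)|\le CN^{-1}\|h\|_{C^1_b(\R,H^1)} .
\end{equation}
The first one is obvious. For the second one, we substitute $A\phi=i(\Dt\phi-\cL\phi)$, integrate by parts in time and use $\|P_{\ge N}e\|_{-1}\le N^{-1}\|e\|$.

As $\Lambda_N(\phi,\cdot)$ is weakly continuous, it suffices to consider time shifts $h$ of $g$. Given $\varepsilon>0$, write $g=g_1+g_2+g_3$, where $g_1\in C^1_b(\R,H^1)$, $g_2\in L^2_b(\R,H^1)$ has finite-dimensional range, and $\|g_3\|_{L^2_b(\R,H^1)}\le\varepsilon$. By \eqref{5.two},
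\[
|\Lambda_N(\phi,h)|\le C_\varepsilon N^{-1}+C\|P_{\ge N}g_2\|_{L^2_b(\R,H^1)}+C\varepsilon .
\]
The middle term tends to zero, because $P_{\ge N}\to0$ in operator norm on a finite-dimensional subspace. Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{theorem}\label{Th.attr} Let {\rm(S)} or {\rm(CH)} hold with $\gamma>0$, and let $g\in L^2_b(\R,H^1)$ be a sum of a time regular and a space regular function. Then \eqref{2.eq} has the strong uniform attractor \eqref{2.attr} in $W$.
\end{theorem}
\begin{proof} By Corollary \ref{Cor.dis}, only assumption 3) of Theorem \ref{Th.abs} remains to be checked. Let $\psi_n(t):=U_{h_n}(t,\tau_n)\xi_n$. These functions are bounded in $H^1$ uniformly in $n$ and $t\ge\tau_n$. After extraction of a subsequence, $h_n\to h\in\cH(g)$ weakly and $\psi_n\to\psi\in\mathcal K_h$ on every compact interval, in the sense of Remark \ref{Rem.comp}. By Theorem \ref{Th.wp}, the limit $\psi$ satisfies the energy equality.

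Fix $I=[-T,0]$. The integrals of $e^{\gamma s}G(\psi_n,h_n)$ over $I$ converge to that of $e^{\gamma s}G(\psi,h)$ by Remark \ref{Rem.comp}. For fixed $N$ we have $P_{<N}\psi_n\to P_{<N}\psi$ strongly in $C(I,H^1)$. Moreover, Lemma \ref{Lem.force} applies to $\mathcal B=\{\psi_n\}\cup\{\psi\}$. Letting $n\to\infty$ and then $N\to\infty$, we get
\[
\int_Ie^{\gamma s}(\nabla\psi_n,\nabla h_n)\,ds\to\int_Ie^{\gamma s}(\nabla\psi,\nabla h)\,ds .
\]
We subtract the equalities \eqref{4.en} for $\psi_n$ and $\psi$ on $I$ and arrive at
\[
\limsup_{n\to\infty}|\cE(\psi_n(0))-\cE(\psi(0))|\le Ce^{-\gamma T},
\]
with $C$ independent of $T$. Hence $\|\psi_n(0)\|_1\to\|\psi(0)\|_1$, and the weak convergence of $\psi_n(0)$ to $\psi(0)$ is strong.
\end{proof}

\begin{example} Boundedness of the force alone is not enough, already in the linear case $f=0$, $\gamma_1=\gamma_2>0$. The reason is the resonance exhibited in \cite{Z} for the wave equation. Let $Ae_n=\lambda_ne_n$, $\|e_n\|_1=1$, $\lambda_n\to\infty$ and $0\ne\chi\in C_0^\infty(0,1)$. Then
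\[
\psi(t)=\sum_{n\ge1}\chi(t-n)e^{-i\lambda_nt}e_n
\]
solves \eqref{2.eq} with $g=\cL\psi+\frac\gamma2\psi\in L^\infty(\R,H^1)$, but its range is not precompact in $H^1$.
\end{example}

\section{The autonomous Cahn--Hilliard equation: regularity and dimension}\label{s6}

In this last section we assume (CH) with $\gamma>0$ and $g=0$, so that the force is $f_0$. We also assume that
\begin{equation}\label{6.F}
F\in C^3(\R),\qquad |F'''(u)|\le C(1+|u|).
\end{equation}
Then $\cA=\mathcal K_0|_{t=0}$ is the global attractor. As in \cite{GSZ,KSZ}, we use the dissipation integral to gain regularity for large negative times, and then carry it forward. All constants are uniform on $\mathcal K_0$.

\begin{lemma}\label{Lem.split} Let $\psi\in\mathcal K_0$. Then $\int_\R[\psi(\cdot+s)-\psi]_1^2\,dt\le C$ for $|s|\le1$. Moreover, $\psi=\psi^\flat+\psi^\sharp$, where the splitting commutes with time shifts and
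\begin{equation}\label{6.split}
\|\psi^\flat\|_{C^1_b(\R,H^2)}+\sup_\R[\psi^\sharp]_1+\int_\R[\psi^\sharp]_1^2\,dt\le C .
\end{equation}
\end{lemma}
\begin{proof} Identity \eqref{4.E} reads $E'=-\gamma\|\nabla v\|^2$, and $\|\Dt u\|_{-1}\le\|\nabla v\|$. So $z=z_1+iz_2:=\psi(\cdot+s)-\psi$ satisfies $\int_\R(\|z_1\|_{-1}^2+\|\nabla z_2\|^2)\,dt\le C$. Furthermore, $\cL z=-i(lz_1+\gamma z_2)$ with a real $l$ bounded in $L^3$, and
\[
\tfrac d{dt}(z_1,z_2)+\|\nabla z_1\|^2=\|\nabla z_2\|^2-\gamma(z_1,z_2)-(lz_1,z_1).
\]
Here $|(z_1,z_2)|\le C\|z_1\|_{-1}\|\nabla z_2\|$ and
\[
|(lz_1,z_1)|\le C\|z_1\|_{L^3}^2\le\tfrac12\|\nabla z_1\|^2+C\|z_1\|_{-1}^2 .
\]
Thus $\int_\R\|z_1\|_1^2dt\le C$. Under (Neu), \eqref{2.mean} then bounds $\langle z_2\rangle$ in $L^2(\R)$. Since $\|\cL z\|\le C\|z\|_1$, the first claim follows.

Let $\psi^\flat:=\chi*\psi$ be the convolution in time with a function $0\le\chi\in C_0^\infty(-1,1)$ of unit integral. The bound for $\psi^\flat$ follows from $A\psi^\flat=i(\chi'*\psi-\chi*\cL\psi)$. The remainder $\psi^\sharp$ is an average over $s$ of the functions $-z$, which gives the rest of \eqref{6.split}.
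\end{proof}

For $\psi_1,\psi_2\in\mathcal K_0$ we put
\[
w:=\psi_1-\psi_2,\qquad l:=\int_0^1F''(\theta u_1+(1-\theta)u_2)\,d\theta .
\]
The next lemma shows that a part of $l$ which is regular in time affects $\|w\|$ only through lower order terms.

\begin{lemma}\label{Lem.nf} For every real $l^\flat\in C^1_b(\R,L^\infty)$ there is a function $\mathcal N(t)$ such that $|\mathcal N|\le C\|w\|_{-1}^2$ and
\begin{equation}\label{6.nf}
\frac d{dt}\big(\|w\|^2+\mathcal N\big)+\frac{3\gamma}4\|w\|^2\le C\|w\|_{-1}^2+\int_\Omega|l-l^\flat||w|^2dx,
\end{equation}
where $C$ depends on the norm of $l^\flat$.
\end{lemma}
\begin{proof} Since $\cL w=-i(l\Re w+\gamma\Im w)$, we have
\begin{equation}\label{6.w}
\frac d{dt}\|w\|^2+\gamma\|w\|^2=\Re\int_\Omega(\gamma+il)w^2dx .
\end{equation}
We use a normal form correction. With $m:=\gamma+il^\flat$, let
\[
\mathcal Q_m(a,b):=\int_0^\infty\!\!\int_\Omega m\,(e^{-sB}a)(e^{-sB}b)\,dx\,ds .
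\]
Then $|\mathcal Q_m(a,b)|\le\frac12\|m\|_{L^\infty}\|a\|_{-1}\|b\|_{-1}$ and $2\mathcal Q_m(w,Bw)=\int_\Omega mw^2dx$. Set $\mathcal N:=\Im\mathcal Q_m(w,w)$. Since $\Dt w=-iBw+iw+\cL w$ and $[w]_0\le C\|w\|$, we get
\[
\mathcal N'=-\Re\int_\Omega mw^2dx+O(\|w\|_{-1}\|w\|).
\]
Adding this to \eqref{6.w} and using the Young inequality, we obtain \eqref{6.nf}.
\end{proof}

\begin{theorem}\label{Th.dim} Under the assumptions of this section, $\cA$ is bounded in $H^2$ and has finite fractal dimension in $H^1$. In the variables $(u,\Dt u)$ of equation \eqref{1.ch}, it is therefore bounded in $H^2\times L^2$ and finite-dimensional in $H^1\times H^{-1}$.
\end{theorem}
\begin{proof} {\it Step 1: time differences.} Let $\psi\in\mathcal K_0$ and take $\psi_1=\psi(\cdot+h)$, $\psi_2=\psi$, where $h>0$ is a small number. Then $\|w\|_{-1}\le Ch$ and, by the Duhamel formula,
\begin{equation}\label{6.duh}
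\|w(t)-(e^{-ihA}-1)\psi(t)\|\le Ch .
\end{equation}
Define $l^\flat$ by the same formula as $l$, with $\Re\psi_j^\flat$ in place of $u_j$. By \eqref{6.F}, \eqref{6.split} and the embedding $H^2\subset L^\infty$, it is bounded in $C^1_b(\R,L^\infty)$ and
\[
|l-l^\flat|\le\tfrac\gamma4+C\big(|\psi_1^\sharp|^2+|\psi_2^\sharp|^2\big).
\]
Fix $I=[t_0,t_1]$ and $N\ge2$, and set
\[
p(t):=[\psi_1^\sharp]_1^2+[\psi_2^\sharp]_1^2,\qquad \nu:=h^2+\sup_I\sum_{j=1,2}\|wP_{\ge N}\psi_j^\sharp\|^2 .
\]
We integrate \eqref{6.nf} over $[s,t]\subset I$ and apply \eqref{3.log}:
\begin{multline*}
\|w(t)\|^2+\frac\gamma2\int_s^t\|w\|^2\le\|w(s)\|^2+\frac12\sup_{[s,t]}\|w\|^2\\
+C_1\nu(1+t-s)+C\log N\int_s^tp\|w\|^2 .
\end{multline*}
On an interval where $\|w\|^2\ge2C_1\nu/\gamma$, the integral on the left absorbs $C_1\nu(t-s)$, and the Gronwall inequality applies. A maximal interval of this kind starts either at $t_0$ or at a point where equality holds. Hence
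\[
\sup_I\|w\|^2\le C(\|w(t_0)\|^2+\nu)N^{C_2\int_Ip\,dt}.
\]
By \eqref{6.split}, we can cut $\R$ into a uniformly bounded number of closed intervals $J_1=(-\infty,T_1],J_2,\dots$ such that $C_2\int_{J_i}p\,dt\le\frac1{10}$ for all $h\le h_0$, with $h_0>0$ uniform. So, if $I$ lies in one of them,
\begin{equation}\label{6.key}
\sup_I\|w\|^2\le CN^{1/10}(\|w(t_0)\|^2+\nu).
\end{equation}

{\it Step 2: the first interval.} By Lemma \ref{Lem.split}, $\|w(t_0)\|\to0$ along a sequence $t_0\to-\infty$. As in \eqref{4.tail}, $\nu\le h^2+CN^{-1}$. Taking $N$ comparable with $h^{-2}$ in \eqref{6.key}, we get $\|w\|\le Ch^{9/10}$ on $J_1$. Now \eqref{6.duh} with $h=(2M)^{-2}$ gives $\|P_M\psi\|\le CM^{-9/5}$. By \eqref{2.bern} and \eqref{6.split}, it follows that $\|P_{\ge N}\psi^\sharp\|_{L^\infty}\le CN^{-3/10}$ on $J_1$.

Thus on $(-\infty,T_1-h]$ we have $\nu\le h^2+CN^{-3/5}\sup\|w\|^2$. For a large fixed $N$, the last term is absorbed in \eqref{6.key}, and $\|w\|\le Ch$. We divide \eqref{6.duh} by $h$ and let $h\to0$. The Fatou lemma gives $\|\psi\|_2\le C$ for $t<T_1$, and weak continuity extends this to $t=T_1$.

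{\it Step 3: the other intervals.} Let $t_0$ be the left end of $J_i$ and suppose that $\|\psi(t_0)\|_2\le C$. Then $\|w(t_0)\|\le Ch$ by \eqref{6.duh}. Let $I=[t_0,t_1]\subset J_i$. By Proposition \ref{Prop.reg}, $S:=2+\sup_I\|\psi\|_2^2$ is finite, and $\|\psi(t+h)\|_2^2\le CS^2$ for $t\in I$ and small $h$. Hence
\[
\nu\le h^2+CN^{-1}S^2\sup_I\|w\|^2 .
\]
We take $N$ comparable with a large multiple of $S^3$. The last term is again absorbed in \eqref{6.key}, so $\sup_I\|w\|^2\le Ch^2S^{3/10}$. Letting $h\to0$ as before, we find $S\le CS^{3/10}$. Thus $S$ is bounded independently of $t_1$. After a bounded number of steps we conclude that $\cA$ is bounded in $H^2$.

{\it Step 4: the dimension.} Trajectories on $\cA$ are now bounded in $H^2$ and Lipschitz in $L^2$. By \eqref{2.bern}, they are uniformly H\"older continuous with values in $L^\infty$. So, for arbitrary $\psi_1,\psi_2\in\mathcal K_0$, the function $l$ is bounded, and its time mollification $l^\flat$ at a fixed small scale satisfies $|l-l^\flat|\le\gamma/4$. By \eqref{6.nf}, for a large fixed $T$,
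\begin{equation}\label{6.sq}
\|w(T)\|\le\tfrac14\|w(0)\|+C\|w\|_{C([0,T],H^{-1})}.
\end{equation}
By \eqref{6.w}, we also have $\|w\|+\|\Dt w\|_{-2}\le C\|w(0)\|$ on $[0,T]$.

We finish with the usual covering argument for short trajectories, see \cite{MP}. Take a subset of $\cA$ of $L^2$-diameter at most $r$. The differences of the trajectories starting from it, divided by $r$, lie in a fixed compact subset of $C([0,T],H^{-1})$. By \eqref{6.sq}, its image at time $T$ is covered by $n_0$ sets of diameter at most $r/2$, where $n_0$ depends neither on the subset nor on $r$. Since $\cA$ is invariant, it is covered by $n_0^j$ sets of diameter $C2^{-j}$ for every $j$. So its fractal dimension in $L^2$ is at most $\log_2n_0$. Finally, $\|w\|_1^2\le\|w\|\|w\|_2\le C\|w\|$, and the dimension in $H^1$ is at most $2\log_2n_0$.
\end{proof}

\end{document}
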